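\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{conj}[lemma]{Conjecture}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\pf}{\noindent{\em Proof: }}
\newcommand{\epf}{\hfill\hbox{\rule{3pt}{6pt}}\par\medskip}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{On Distance-Regular Graphs with Intersection Number $c_2=1$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A distance-regular graph with $c_2=1$ is the point graph of a geometry with $s+1$ points on each line and $t+1$ lines through each point. We prove that $t\geq 2$ implies $s\leq Ct^9$ for an absolute constant $C$, apart from one family of intersection arrays with $t=4$ and diameter three. It follows that the diameter of a distance-regular graph with valency at least three is bounded in terms of its smallest eigenvalue, which proves a conjecture of Koolen and Bang. We also prove that in a distance-regular graph with valency $k$ and girth at least eight, every eigenvalue other than $\pm k$ has absolute value at most $4k^{9/10}$.
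\end{abstract}

\section{Introduction}

In this paper we bound the diameter of a distance-regular graph with valency at least three by a function of its smallest eigenvalue. We obtain this bound by extending the inequalities of D.~G.~Higman \cite{higman} and of W.~H.~Haemers and C.~Roos \cite{hr}, with a larger exponent, from generalized polygons to distance-regular graphs with $c_2=1$. (Definitions are collected in Section 2.)

The study of distance-regular graphs with a fixed smallest eigenvalue was reduced to the geometric case by J.~H.~Koolen and S.~Bang \cite{kb}. Their work and the proof of the Bannai--Ito conjecture \cite{bdkm} give the following result.

\begin{theorem}{\em (cf. \cite[Theorem 9.10]{dkt})}
For each integer $m\geq 2$, all but finitely many distance-regular graphs with valency and diameter at least three and smallest eigenvalue at least $-m$ are geometric.
\end{theorem}

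They conjectured \cite[Conjecture 7.5]{kb} that the geometric graphs which remain have diameter bounded in terms of $m$, and they proved this for $c_2\geq 2$. A similar question had been asked by H.~Suzuki \cite[Problem 3.1.1]{suzuki}. For $c_2=1$ the conjecture has been reduced to bounding the head, see \cite[Section 5]{kcy}. The recent structure theorem of C.~Lv and J.~H.~Koolen \cite{lk} assumes $c_2\geq 2$, and the diameter bounds of K.~Chen \cite{chen} involve the valency and further intersection numbers.

A distance-regular graph with $c_2=1$ has an order $(s,t)$: its maximal cliques have $s+1$ vertices, and each vertex is in $t+1$ of them. A bound on the smallest eigenvalue bounds $t$, so the problem is to control $s$. The thick generalized hexagons and octagons satisfy $s\leq t^3$ and $s\leq t^2$, respectively \cite{hr,higman}. Our main result is an inequality of this kind with no assumption on the diameter or on the later intersection numbers.

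\begin{theorem}\label{higman}
There is an absolute constant $C$ with the following property. Suppose that $\Gamma$ is a distance-regular graph with diameter $D\geq 2$, intersection number $c_2=1$ and order $(s,t)$, where $t\geq 2$. Then either $s\leq Ct^9$, or $t=4$, the number $s+1$ is a square and $\Gamma$ has intersection array
\begin{equation}\label{exc}
\{5s,\,4s,\,4(s-4);\ 1,\,1,\,25\}.
\end{equation}
\end{theorem}

No graph with array (\ref{exc}) is known; we return to this family in the last section. Theorem \ref{higman} has the following two consequences, the second of which contains the conjecture.

\begin{theorem}\label{finite}
Let $m\geq 2$ be an integer. With finitely many exceptions, a distance-regular graph with valency at least three, diameter $D\geq 2$, $c_2=1$ and smallest eigenvalue at least $-m$ either is the point graph of a generalized $2D$-gon of order $(s,1)$ with $D\in\{3,4,6\}$, or has intersection array (\ref{exc}).
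\end{theorem}

\begin{theorem}\label{diam}
For each integer $m\geq 2$ there is a number $D(m)$ such that every distance-regular graph with valency at least three and smallest eigenvalue at least $-m$ has diameter at most $D(m)$.
\end{theorem}

The same method shows that a distance-regular graph without short cycles has small eigenvalues. The spectral gap theorem of B.~Kivva \cite{kivva} gives a bound of the form $(1-\epsilon)k$, with $\epsilon$ depending on the diameter. For head at least three we gain a power, whatever the diameter is.

\begin{theorem}\label{eigen}
Suppose that $\Gamma$ is a distance-regular graph with valency $k$, $c_2=1$ and head $h\geq 3$. Put $\delta:=\lfloor\frac{h-1}{2}\rfloor/(2h+2)$, so that $\delta\geq\frac1{10}$. Then every eigenvalue $\theta\neq\pm k$ satisfies
\[
-1-3b_1^{\,1-\delta}\leq\theta\leq a_1+3b_1^{\,1-\delta}.
\]
In particular, if the girth of $\Gamma$ is at least eight, then $|\theta|\leq 4k^{9/10}$.
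\end{theorem}

The condition $h\geq 3$ is needed, as the Odd graph with valency $k\geq 4$ has head two and eigenvalues $k-2$ and $1-k$. For geometric graphs with $s\geq 2$ and $h\geq 3$, Theorem \ref{eigen} gives the reverse inequality $t\leq 3^{10}s^9$ (Corollary \ref{reverse}). Inequalities in this direction were found by A.~Hiraki and J.~H.~Koolen \cite{hk} in their work on regular near polygons; the exponent in their general bound grows with $D/h$.

The tree bound of P.~Terwilliger \cite{terw} estimates the multiplicity of an eigenvalue by means of an isometric subtree. It yields inequalities of Higman type when it is compared with the number of vertices, as in \cite{hk}. Our main step is different. We take the mutually orthogonal subspaces provided by a subtree, and project on them a vertex which is just far enough away to lie on short cycles with its leaves. Bessel's inequality then gives an estimate in which neither the diameter nor the number of vertices appears. One family of arrays survives these estimates. We treat it by adding up nearly opposite eigenvalues, an idea which goes back to the work of E.~Bannai and T.~Ito \cite{bi} and R.~M.~Damerell \cite{damerell} on Moore graphs.

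Sections 2 and 3 contain definitions and auxiliary results. Theorem \ref{eigen} is proved in Section 4. In Section 5 we study graphs for which $s$ is much larger than $t$, and in Section 6 we determine their dual graphs and prove Theorem \ref{higman}. In Section 7 we deduce Theorems \ref{finite} and \ref{diam} and state two conjectures.

\section{Definitions}

Our graphs are finite and simple, and our general reference is \cite{bcn}. A connected graph $\Gamma$ with diameter $D$ and distance function $d$ is {\em distance-regular} if, whenever $d(x,y)=i$, the numbers $c_i$, $a_i$, $b_i$ of neighbours of $y$ at distance $i-1$, $i$, $i+1$ from $x$ depend only on $i$. The valency is $k=b_0$, and the {\em intersection array} is $\{b_0,\ldots,b_{D-1};c_1,\ldots,c_D\}$. The $b_i$ are non-increasing and the $c_i$ are non-decreasing. The adjacency matrix $A$ has exactly $D+1$ distinct eigenvalues.

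Let $\theta$ be an eigenvalue with multiplicity $f$. Its {\em standard sequence} is given by $u_0=1$, $u_1=\theta/k$ and $c_iu_{i-1}+a_iu_i+b_iu_{i+1}=\theta u_i$. The orthogonal projection on its eigenspace has entries $fu_{d(x,y)}/|V(\Gamma)|$. Hence there is a {\em representation} $x\mapsto\bar x\in\mathbb{R}^f$ with
\[
\ip{\bar x}{\bar y}=u_{d(x,y)},\qquad \sum_{y\sim x}\bar y=\theta\bar x
\]
(\cite[Proposition 4.4.1]{bcn}).

Suppose that $D\geq 2$ and $c_2=1$. We call the vertices {\em points} and the maximal cliques {\em lines}. Each edge lies in a unique line, each line has $s+1$ points, where $s=a_1+1$, and each point is on $t+1=k/s$ lines. We say that $\Gamma$ has {\em order} $(s,t)$, and we put
\[
q:=st=b_1.
\]
The {\em head} $h$ is the largest $i$ with $b_i=b_1$. The {\em incidence graph} $\Delta$ is the bipartite graph of points and lines, and the {\em dual graph} $\Gamma^*$ has the lines as vertices, two being adjacent when they meet. The valency of $\Gamma^*$ is $k^*=t(s+1)$. Writing $\partial$ and $d^*$ for the distances in $\Delta$ and $\Gamma^*$, we have
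\[
\partial(x,y)=2d(x,y),\qquad \partial(x,L)=2d(x,L)+1,\qquad \partial(L,M)=2d^*(L,M)
\]
for points $x,y$ and lines $L,M$. If $B$ is the point-line incidence matrix and $A^*$ is the adjacency matrix of $\Gamma^*$, then
\[
BB^T=A+(t+1)I,\qquad B^TB=A^*+(s+1)I.
\]
For an eigenvalue $\theta$ of $\Gamma$ we write
\[
\lambda:=\theta+t+1\geq 0,\qquad \xi:=\theta-a_1=\lambda-s-t.
\]

A walk in $\Delta$ is {\em reduced} if it never returns at once along the edge just used. The {\em children} of a reduced walk of positive length are the vertices by which it can be continued. There are $t$ of them if the walk ends in a point, and $s$ if it ends in a line.

\section{Some Useful Results}

We begin with three elementary lemmas.

\begin{lemma}\label{growth}
Let $|\xi|\geq R\geq 2\sqrt q$ and $\rho:=R/(2q)$. Suppose that real numbers $y_0,\ldots,y_n$ satisfy $|y_1|\geq\rho|y_0|$ and $qy_{i+1}=\xi y_i-y_{i-1}$ for $1\leq i<n$. Then $|y_{i+1}|\geq\rho|y_i|$ for $0\leq i<n$.
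\end{lemma}
\pf If $|y_i|\geq\rho|y_{i-1}|$, then $|y_{i-1}|\leq\frac R2|y_i|$, and so $q|y_{i+1}|\geq\frac R2|y_i|$. \epf

For a finite family $X$ of vectors in a Euclidean space, let $W(X)$ be the span of the differences of its members.

\begin{lemma}\label{proj}
(i) If $\ip ab$ is the same for all $a\in X$ and $b\in X'$, then $W(X)$ and $W(X')$ are orthogonal.\\
(ii) Let $\Lambda>0$ be such that $\|\sum_{a\in X}r_aa\|^2\leq\Lambda\sum r_a^2$ whenever $\sum r_a=0$. Let $w$ be a vector, and let $\mu$ be the mean of the numbers $\ip wa$, $a\in X$. Then the projection of $w$ on $W(X)$ has squared norm at least $\Lambda^{-1}\sum_{a\in X}(\ip wa-\mu)^2$.\\
(iii) If the Gram matrix of $X$ is $\Lambda I+cJ$, where $\Lambda>0$ and $J$ is the all-ones matrix, then (ii) applies with this $\Lambda$, and $\dim W(X)=|X|-1$.
\end{lemma}
\pf Parts (i) and (iii) are clear. For (ii), put $r_a:=\ip wa-\mu$ and $V:=\sum r_a^2$. The vector $\sum r_aa$ lies in $W(X)$, has inner product $V$ with $w$, and has squared norm at most $\Lambda V$. \epf

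The hypothesis of (i) will come from the following observation.

\begin{quote}
$(*)$ Extend a reduced walk of positive length by $j$ steps in two different ways. Then any child of the first extension is joined to any child of the second by a reduced walk whose length is at most $2j+2$ and does not depend on the two children.
\end{quote}

\begin{lemma}\label{tri}
Suppose that $\Gamma$ is a distance-regular graph with $n$ vertices, valency $k$ and diameter $D$. Let $T$ be the symmetric tridiagonal matrix with
\[
T_{ii}=k-b_i-c_{i+1}\quad(0\leq i<D),\qquad T_{i-1,i}=\sqrt{b_ic_i}\quad(1\leq i<D).
\]
The eigenvalues of $T$ are the eigenvalues $\theta\neq k$ of $\Gamma$. If $\omega$ is the square of the first entry of a unit $\theta$-eigenvector of $T$, then $\theta$ has multiplicity $nk\omega/(k-\theta)$ in $\Gamma$.
\end{lemma}
\pf Let $S$ be the symmetric tridiagonal matrix with $S_{ii}=a_i$ and $S_{i,i+1}=\sqrt{b_ic_{i+1}}$. It has the same distinct eigenvalues as $\Gamma$, and the multiplicity of $\theta$ is $n$ times the square of the first entry of a unit $\theta$-eigenvector of $S$ (\cite[Theorem 4.1.4]{bcn}). Let $G$ be the $D\times(D+1)$ matrix whose non-zero entries are $G_{ii}=\sqrt{b_i}$ and $G_{i,i+1}=-\sqrt{c_{i+1}}$. Then $G^TG=kI-S$ and $GG^T=kI-T$. If $y$ is a unit $\theta$-eigenvector of $T$, then $G^Ty/\sqrt{k-\theta}$ is one of $S$, and its first entry is $y_0\sqrt{k/(k-\theta)}$. \epf

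We also need two known theorems. The first is due to S.~Bang, A.~Dubickas, J.~H.~Koolen and V.~Moulton \cite{bdkm}.

\begin{theorem}\label{bdkm}
For each $k\geq 3$, the number of distance-regular graphs with valency $k$ is finite.
\end{theorem}

The second is the non-existence of Moore geometries, due to R.~M.~Damerell, M.~A.~Georgiacodis and F.~J.~Fuglister (\cite{dg,damerell2,fug1,fug2}, cf. \cite[Section 6.8]{bcn}).

\begin{theorem}\label{moore}
For $s,t\geq 2$, no distance-regular graph with diameter at least three has intersection array $\{t(s+1),st,\ldots,st;1,\ldots,1\}$.
\end{theorem}

\section{Distance-Regular Graphs with Head at Least Three}

In this section we prove Theorem \ref{eigen}. The proof shows the projection argument in its simplest form.

\medskip
\noindent{\em Proof of Theorem \ref{eigen}:}
Consider a reduced walk of length $2i>0$ from a point $v$ to a point $y$. We call the $q$ neighbours of $y$ in $\Gamma$ which are not on the last line of the walk its {\em successors}. If $d(v,y)=i\leq h$, then all points of the last line are within distance $i$ of $v$, and $b_i=q$ shows that all successors have distance $i+1$ from $v$. By induction, the ends of a reduced walk of length $2i\leq 2h+2$ between points have distance $i$ in $\Gamma$. It follows that $(c_i,a_i,b_i)=(1,s-1,q)$ for $1\leq i\leq h$.

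Put $R:=\min\{|\xi|,|\theta+1|\}$. As $R=\theta-a_1$ for $\theta\geq a_1$ and $R=-\theta-1$ for $\theta\leq-1$, it is enough to show that $R\leq 3q^{1-\delta}$. We may assume that $R\geq 2\sqrt q$. Put $\rho:=R/(2q)$, and note that $\rho\leq 1$ because $-t-1\leq\theta\leq k$.

We have $qu_{i+1}=\xi u_i-u_{i-1}$ for $1\leq i\leq h$. Define $\mu$ by $q\mu=\xi u_{h+1}-u_h$, and put
\[
\alpha_i:=u_i-u_{i+1}\quad(0\leq i\leq h),\qquad \alpha_{h+1}:=u_{h+1}-\mu.
\]
Then $\alpha_0>0$ and $q\alpha_1=(\theta+1)\alpha_0$, so Lemma \ref{growth} gives $|\alpha_i|\geq\rho^i\alpha_0$ for $0\leq i\leq h+1$.

Let $j:=\lfloor\frac{h-1}2\rfloor$. Fix a reduced walk of length $2(h+1-j)$ from a point $v$, and let $v'$ be its second point. The walk has $q^j$ reduced extensions of length $2h+2$. For each of them, let $X$ be the family of vectors $\bar z$, where $z$ runs through its successors. As in $(*)$, successors of two different extensions are joined by a reduced walk whose length is at most $4j+4\leq 2h+2$ and depends only on the extensions. So the $q^j$ spaces $W(X)$ are mutually orthogonal. They are also orthogonal to $\bar v'$, as all successors have distance $h+1$ from $v'$. Let $p(X)$ be the squared norm of the projection of $\bar v$ on $W(X)$. By Bessel's inequality,
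\begin{equation}\label{bessel}
\sum_Xp(X)\leq\|\bar v-u_1\bar v'\|^2=1-u_1^2.
\end{equation}
We claim that
\begin{equation}\label{claim}
p(X)\geq\tfrac1{16}\rho^{2h+2}(1-u_1^2).
\end{equation}
Let $y$ be the end of the extension. Taking the inner product of $\sum_{z\sim y}\bar z=\theta\bar y$ with $\bar v$, we see that the mean of $\ip{\bar v}{\bar z}$ over the successors is $\mu$. As $b_{h+1}<q$, some successor has distance $h$ or $h+1$ from $v$.

Suppose first that $s=1$. Put $\gamma_i:=\alpha_i+\alpha_{i+1}$. Then $\gamma_0=1-u_2=\frac kq(1-u_1^2)$, so $0<1-u_1^2\leq\gamma_0\leq 4\alpha_0$. Also $q\gamma_1=\theta\gamma_0$, so $|\gamma_h|\geq\rho^h\gamma_0$ by Lemma \ref{growth}. Thus both $u_h-\mu=\gamma_h$ and $u_{h+1}-\mu=\alpha_{h+1}$ have absolute value at least $\rho^{h+1}\gamma_0/4$. Lemma \ref{proj} with $\Lambda=\gamma_0$ gives (\ref{claim}).

Suppose next that $s\geq 2$. We distinguish three cases.
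\begin{itemize}
\item[(a)] Some successor $z$ has distance $h$ from $v$. The line through $y$ and $z$ has no point at distance $h-1$ from $v$, so $b_h=q$ shows that its other points have distance $h+1$ from $v$. Lemma \ref{proj}, applied to $z$ and a second successor on this line, gives $p(X)\geq\alpha_h^2/(2\alpha_0)$.
\item[(b)] Case (a) does not occur, but some line through $y$ has successors at distances $h+1$ and $h+2$ from $v$. As $\mu$ lies between $u_{h+1}$ and $u_{h+2}$, these two successors give $p(X)\geq(u_{h+1}-u_{h+2})^2/(2\alpha_0)\geq\alpha_{h+1}^2/(2\alpha_0)$.
\item[(c)] Otherwise at least $s$ successors have distance $h+1$ from $v$. On vectors with sum zero, the eigenvalues of the Gram matrix of $X$ are among $\alpha_0$ and $\alpha_0+s\alpha_1=\lambda\alpha_0/t$. Both are at most $3s\alpha_0$, since $\lambda\leq(s+1)(t+1)$. Hence $p(X)\geq\alpha_{h+1}^2/(3\alpha_0)$.
\end{itemize}
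In each case $p(X)\geq\rho^{2h+2}\alpha_0/3$, and (\ref{claim}) follows from $1-u_1^2\leq 2\alpha_0$.

As $\theta\neq\pm k$, Inequalities (\ref{bessel}) and (\ref{claim}) give $q^j\rho^{2h+2}\leq 16$. Therefore $R=2q\rho\leq 2\cdot16^{1/8}q^{1-\delta}<3q^{1-\delta}$. Finally, girth at least eight implies $a_1=0$, $c_2=1$ and $h\geq 3$, which gives the last statement. \epf

\begin{cor}\label{reverse}
Suppose that $\Gamma$ is a geometric distance-regular graph with $c_2=1$, head at least three and order $(s,t)$, where $s\geq 2$. Then $t\leq 3^{10}s^9$. For each $s$ there are only finitely many such graphs.
\end{cor}
\pf Being geometric means here that the lines are Delsarte cliques, that is, that $-k/s=-t-1$ is the smallest eigenvalue. Theorem \ref{eigen} gives $t\leq 3(st)^{9/10}$. Now apply Theorem \ref{bdkm}. \epf

\section{Distance-Regular Graphs with Large Lines}

Throughout this section, $\Gamma$ is a distance-regular graph with $D\geq 2$, $c_2=1$ and order $(s,t)$, where
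\begin{equation}\label{large}
t\geq 2,\qquad s>2^{20}t^9.
\end{equation}
We will show that $B^TB$ is non-singular, and that at most two of the numbers $c_1,\ldots,c_D$ differ from $1$.

As $s>t$, there are fewer lines than points. So $-t-1$ is the smallest eigenvalue and $\Gamma$ is geometric. We recall the following facts from \cite{bhk} and \cite[Section 4]{kb}. Every point is within distance $D-1$ of every line. If $d(x,L)=i$, then the number $\psi_i$ of points of $L$ at distance $i$ from $x$ depends only on $i$. If $d(x,y)=i$, then the number $\tau_i$ of lines through $y$ at distance $i-1$ from $x$ depends only on $i$. We have $\tau_0=0$, $\tau_D=t+1$ and
\[
c_i=\tau_i\psi_{i-1},\qquad b_i=(t+1-\tau_i)(s+1-\psi_i).
\]
In particular, $\tau_i\leq t$ and $\psi_i\leq s$ for $i<D$. Replacing $x$ by a neighbour closer to $L$, or to $y$, shows that the $\psi_i$ and the $\tau_i$ are non-decreasing. Put
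\[
\ell:=\max\{i\mid c_i=1\},\qquad \psi:=\psi_\ell,\qquad \tau:=\tau_{\ell+1}.
\]
Then $2\leq\ell\leq D-1$, and $\tau_i=\psi_{i-1}=1$ for $1\leq i\leq\ell$.

\begin{lemma}\label{girth}
(i) A reduced walk in $\Delta$ of length at most $2\ell+1$ is a shortest path. If its length is at most $2\ell$, then it is the only shortest path between its ends.\\
(ii) If $d(x,M)=\ell$, then $\psi$ lines through $x$ have distance $\ell$ from $M$ in $\Gamma^*$, and the others have distance $\ell+1$.\\
(iii) $\psi\leq\tau$ and $\tau\geq 2$.
\end{lemma}
\pf Take a point $x$ on a shortest cycle of $\Delta$. The opposite vertex of the cycle has two neighbours closer to $x$, so its distance from $x$ exceeds $2\ell$. Hence $\Delta$ has girth at least $4\ell+2$, and (i) follows. By (i), a shortest path from $x$ to $M$ in (ii) is determined by its last point, and also by its first line. This proves (ii). Let $y\in M$ have distance $\ell+1$ from $x$. The $\psi$ lines in (ii) have distance $\ell$ from $y$, so $\psi\leq\tau$. As $\tau\psi=c_{\ell+1}\geq 2$, we obtain (iii). \epf

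Let $\theta$ be an eigenvalue of $\Gamma$. For a line $L$ put $\bar L:=\sum_{x\in L}\bar x$. If $d(v,L)=i$, then $\ip{\bar v}{\bar L}$ equals
\[
w_i:=\psi_iu_i+(s+1-\psi_i)u_{i+1}.
\]
By Lemma \ref{girth} (i),
\begin{equation}\label{lines}
\ip{\bar L}{\bar L}=(s+1)w_0,\qquad \ip{\bar L}{\bar M}=w_{j-1}+sw_j\quad\mbox{if }1\leq d^*(L,M)=j\leq\ell.
\end{equation}
Since $\sum_{L\ni y}\bar L=\lambda\bar y$, we also have $\lambda u_i=\tau_iw_{i-1}+(t+1-\tau_i)w_i$. Put $\alpha_i:=u_i-u_{i+1}$ for $0\leq i<D$, put $\beta_i:=w_{i-1}-w_i$ for $1\leq i<D$, and let $\beta_0:=\beta_D:=0$. Taking differences gives
\[
\beta_i=\psi_{i-1}\alpha_{i-1}+(s+1-\psi_i)\alpha_i,\qquad
\lambda\alpha_i=\tau_i\beta_i+(t+1-\tau_{i+1})\beta_{i+1},
\]
for $1\leq i<D$ and $0\leq i<D$, respectively. In particular $t\beta_1=\lambda\alpha_0$. With
\[
e_i:=\tau_i(s+1-\psi_i),\qquad g_i:=\psi_i(t+1-\tau_{i+1}),
\]
we find for $1\leq i<D$ that
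\begin{equation}\label{beta}
\lambda\beta_i=\psi_{i-1}\tau_{i-1}\beta_{i-1}+(g_{i-1}+e_i)\beta_i+(s+1-\psi_i)(t+1-\tau_{i+1})\beta_{i+1}.
\end{equation}
Let $Z$ be the symmetric tridiagonal matrix, indexed by $1,\ldots,D-1$, with $Z_{ii}=g_{i-1}+e_i$ and $Z_{i,i+1}=\sqrt{e_ig_i}$. It is similar to the matrix of (\ref{beta}). As $\beta_1\neq 0$ for $\theta\notin\{k,-t-1\}$, the eigenvalues of $Z$ are the $D-1$ numbers $\lambda$ belonging to these $\theta$.

The next proposition is the main step.

\begin{prop}\label{second}
If $D\geq\ell+2$, then every eigenvalue of $Z$ is at most $\frac32(s+1)$.
\end{prop}
\pf Suppose that $\theta\neq k$ and $\lambda>\frac32(s+1)$. Then $\beta_1>0$ and $\xi\geq s/4\geq 2\sqrt q$. Put $\rho:=\xi/(2q)\geq 1/(8t)$. For $1\leq i<\ell$, Equation (\ref{beta}) reads $q\beta_{i+1}=\xi\beta_i-\beta_{i-1}$, and for $i=\ell$ it reads
\[
(s+1-\psi)(t+1-\tau)\beta_{\ell+1}=(\xi+\psi-1)\beta_\ell-\beta_{\ell-1}.
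\]
By Lemma \ref{growth}, $|\beta_\ell|\geq\rho^{\ell-1}\beta_1$ and $|\beta_{\ell-1}|\leq\frac\xi2|\beta_\ell|$. Hence
\begin{equation}\label{betabound}
(t+1-\tau)|\beta_{\ell+1}|\geq\frac{\xi}{2s}|\beta_\ell|\geq t\rho^\ell\beta_1.
\end{equation}

Fix a reduced walk of length $\ell+3\leq 2\ell+1$ from a point $v$, and let $v'$ be its second point. Extend it by $\ell-1$ steps to a shortest path of length $2\ell+2$. By Lemma \ref{girth}, any child may be chosen at each step but the last, and for the last step there are $s+1-\psi\geq s/2$ choices. Exactly $j:=\lfloor\ell/2\rfloor$ of the steps lead to points, so there are at least $s^j/2$ extensions.

For each extension, let $X$ be the family of the $t$ vectors $\bar M$, where $M$ runs through its children. By $(*)$, Lemma \ref{girth} (i) and (\ref{lines}), the spaces $W(X)$ are mutually orthogonal. Each child $M$ satisfies $\partial(v',M)=2\ell+1$, so these spaces are orthogonal to $\bar v'$. By (\ref{lines}), Lemma \ref{proj} (iii) applies to $X$ with $\Lambda=s\beta_1$. Of the $t$ children, $\tau-1\geq 1$ have distance $\ell$ from $v$, and $t+1-\tau\geq 1$ have distance $\ell+1$. So by (\ref{betabound}), the projection of $\bar v$ on $W(X)$ has squared norm at least
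\[
\frac{(\tau-1)(t+1-\tau)}{t}\cdot\frac{\beta_{\ell+1}^2}{s\beta_1}
\geq\frac{\rho^{2\ell}\beta_1}{s}
=\frac{\rho^{2\ell}\lambda\alpha_0}{st}
\geq\frac{\rho^{2\ell}\alpha_0}{t}.
\]
The sum of these squared norms is at most $\|\bar v-u_1\bar v'\|^2\leq 2\alpha_0$. As $2\ell\leq 6j$, we obtain $s^j\leq 4t(8t)^{6j}$. Thus $s\leq 2^{20}t^7$, contrary to (\ref{large}). \epf

We can now bound the size of $\Gamma^*$ without knowing the diameter.

\begin{lemma}\label{count}
If $D\geq\ell+2$, then $\psi_{\ell+1}\geq\frac14(s+1)$. In all cases, the number $n^*$ of lines is at most $8t^2q^\ell$.
\end{lemma}
\pf Let $n_i$ be the number of lines at distance $i$ from a given point. Then $n_0=t+1$, and counting incidences with the points at distance $i$ gives
\[
\frac{n_i}{n_{i-1}}=\frac{(s+1-\psi_{i-1})(t+1-\tau_i)}{\tau_i\psi_i}\qquad(1\leq i<D).
\]
Hence $n_i\leq(t+1)q^i$ for $i\leq\ell$, and $n_0+\cdots+n_\ell\leq 2(t+1)q^\ell$.

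Let $D\geq\ell+2$. Proposition \ref{second} gives $2(s+1-\psi_{\ell+1})\leq e_{\ell+1}\leq\frac32(s+1)$. So $\psi_{\ell+1}\geq\frac14(s+1)$ and $n_{\ell+1}\leq 2tn_\ell$.

Let $D\geq\ell+3$. The principal submatrix of $Z$ on $\{\ell+1,\ell+2\}$ has diagonal entries at least $e_{\ell+1}$ and $g_{\ell+1}$, so it has an eigenvalue at least $e_{\ell+1}+g_{\ell+1}$. Thus
\[
2(s+1-\psi_{\ell+1})+(t+1-\tau_{\ell+2})\psi_{\ell+1}\leq\tfrac32(s+1).
\]
This forces $\tau_{\ell+2}=t$ and $\psi_{\ell+1}\geq\frac12(s+1)$. By monotonicity, $n_i\leq n_{i-1}/2$ for $\ell+2\leq i<D$.

In all cases $n^*\leq(2+4t)(t+1)q^\ell\leq 8t^2q^\ell$. \epf

Next we compare this estimate with the tree bound, which we prove in the form that we need.

\begin{prop}\label{narrow}
Every eigenvalue $\lambda\neq(s+1)(t+1)$ of $B^TB$ satisfies $|\lambda-s-t|<s/(4t)$. In particular, $B^TB$ is non-singular.
\end{prop}
\pf Suppose that $\xi:=\lambda-s-t$ satisfies $|\xi|\geq s/(4t)$. By (\ref{large}), $|\xi|\geq\max\{2\sqrt q,4t\}$. Put $\rho:=|\xi|/(2q)$. Let $f$ be the multiplicity of $\lambda$, and let $E^*$ be the orthogonal projection on its eigenspace.

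The projection for a non-zero eigenvalue of $B^TB$ is a multiple of $B^TEB$, where $E$ is the projection for the same eigenvalue of $BB^T$. By (\ref{lines}), its $(L,M)$-entry depends only on $d^*(L,M)$ as long as $d^*(L,M)\leq\ell$. The projections add up to $I$, so this holds for the eigenvalue $0$ as well. We may therefore write $E^*_{LM}=fu^*_i/n^*$ for $d^*(L,M)=i\leq\ell$, with $u^*_0=1$. From $A^*E^*=(\xi+t-1)E^*$ and Lemma \ref{girth} (i) we get
\[
u^*_1=\frac{\xi+t-1}{q+t}<1,\qquad qu^*_{i+1}=\xi u^*_i-u^*_{i-1}\quad(1\leq i<\ell).
\]
Here $|u^*_1|\geq\rho$, so $|u^*_\ell|\geq\rho^\ell$ by Lemma \ref{growth}. There are $k^*q^{\ell-1}\geq q^\ell$ lines at distance $\ell$ from a given line. The diagonal of $(E^*)^2=E^*$ now gives $f/n^*\geq(f/n^*)^2q^\ell\rho^{2\ell}$, and by Lemma \ref{count},
\begin{equation}\label{fupper}
f\leq 8t^2\rho^{-2\ell}.
\end{equation}

Extend a directed edge of $\Delta$ by $\ell-1$ reduced steps in all possible ways, and consider the children of the extensions. We can choose the direction so that they are all lines, or so that they are all points.

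If $\lambda=0$, we choose lines and represent them by the columns of $E^*$. There are $t^{\lceil\ell/2\rceil}s^{\lfloor\ell/2\rfloor}$ children, in families of size $t$. By $(*)$ and Lemma \ref{proj}, these families give mutually orthogonal spaces of dimension $t-1\geq t/2$. So $f\geq q^j/2$, where $j:=\lfloor\ell/2\rfloor$. As $\rho\geq 1/(2t)$, Inequality (\ref{fupper}) gives $q^j\leq 16t^2(2t)^{6j}$, and hence $q\leq 2^{10}t^8$.

If $\lambda\neq 0$, then $f$ is also the multiplicity of the eigenvalue $\lambda-t-1\neq k$ of $\Gamma$. We choose points and use the representation for this eigenvalue. In the same way, $f\geq s^{\lceil\ell/2\rceil}t^{\lfloor\ell/2\rfloor}/2\geq q^{\ell/2}/2$. As $\rho\geq 1/(8t^2)$, we get $q^{\ell/2}\leq 16t^2(8t^2)^{2\ell}$, and hence $q\leq 2^{16}t^{10}$.

Both conclusions contradict (\ref{large}). \epf

\begin{cor}\label{short}
We have $D\in\{\ell+1,\ell+2\}$. The all-ones matrix is a polynomial of degree $D-1$ in $A^*$, and so $\Gamma^*$ has diameter at most $D-1$.
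\end{cor}
\pf By Proposition \ref{narrow}, the eigenvalues of $Z-(s+t)I$, and hence its entries, are less than $s/(4t)$ in absolute value. Suppose that $D\geq\ell+3$. As $g_\ell\leq t^2$, the entry $Z_{\ell+1,\ell+1}$ shows that $e_{\ell+1}\geq s/4$. By Lemma \ref{count}, $g_{\ell+1}\geq\psi_{\ell+1}\geq s/4$. Then $Z_{\ell+1,\ell+2}\geq s/4$, a contradiction.

As $B^TB$ is non-singular, its distinct eigenvalues are the $D$ non-zero eigenvalues of $BB^T$. So $\Gamma^*$ is a connected regular graph with exactly $D$ distinct eigenvalues, and the second statement follows. \epf

\section{Dual Graphs and Proof of Theorem \ref{higman}}

We now treat the two cases of Corollary \ref{short}. In the first two propositions we keep the assumptions and notation of Section 5. The computation in the first is the usual integrality test for strongly regular graphs with $\mu=1$, cf. \cite{bd}.

\begin{prop}\label{caseone}
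If $D=\ell+1$, then $t=4$, the number $s+1$ is a square, and $\Gamma$ has intersection array (\ref{exc}).
\end{prop}
\pf The diameter of $\Gamma^*$ is at most $\ell$, so $\psi=t+1$ by Lemma \ref{girth} (ii). By Lemma \ref{girth} (i), $\Gamma^*$ is distance-regular with diameter $\ell$ and intersection array $\{k^*,q,\ldots,q;1,\ldots,1\}$. Theorem \ref{moore} gives $\ell=2$. Hence $\Gamma$ has intersection array $\{s(t+1),st,t(s-t);1,1,(t+1)^2\}$.

The eigenvalues of $\Gamma^*$ other than $k^*$ are $(t-2\pm\eta)/2$, where $\eta:=\sqrt{t^2+4q}$. Their multiplicities $f_\pm$ add up to $k^*(q+1)$, and $\mathrm{Tr}(A^*)=0$ gives
\[
(f_--f_+)\eta=(q+t)(t+(t-2)q)>0.
\]
So $\eta$ is an integer which divides the right-hand side. As $4q\equiv-t^2\pmod\eta$, it divides $t^2(t-4)(t^2-2t-4)$. For $t\neq 4$ this number is non-zero and has absolute value at most $t^5$, so that $4q<t^{10}$, contrary to (\ref{large}). Thus $t=4$ and $\eta^2=16(s+1)$. \epf

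\begin{prop}\label{casetwo}
If $D=\ell+2$, then $\Gamma^*$ is distance-regular with diameter $\ell+1$ and intersection array
\begin{equation}\label{family}
\{t(s+1),\,st,\ldots,st,\,s(t-p);\ 1,\ldots,1,\,sp+2p+1\}
\end{equation}
for an integer $p$ with $1\leq p\leq(t-1)/2$.
\end{prop}
\pf Here $\psi\leq\tau\leq t$. Put $p:=\psi-1$. By Lemma \ref{girth}, $\Gamma^*$ has intersection numbers $c^*_i=1$ for $1\leq i\leq\ell$, $b^*_i=q$ for $1\leq i<\ell$, and $b^*_\ell=s(t+1-\psi)=s(t-p)>0$. By Corollary \ref{short}, its diameter is $\ell+1$, and the number $c$ of shortest paths between two lines at distance $\ell+1$ is constant. So $\Gamma^*$ is distance-regular with $c^*_{\ell+1}=c$.

If $d^*(L,M)=\ell+1$, then by Lemma \ref{girth} (ii) exactly $c/\psi$ points of $M$ have distance $\ell$ from $L$, and the others have distance $\ell+1$. Fix a point $v$ and a line $M$ with $d(v,M)=\ell$. Counting the pairs $(L,y)$ with $v\in L$, $y\in M$ and $d(y,L)=\ell+1$ in two ways gives
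\[
(t+1-\psi)(s+1-c/\psi)=(s+1-\psi)(t+1-\tau).
\]
Thus $c=\psi(s+1)-r(s-p)$, where $r:=\psi(t+1-\tau)/(t+1-\psi)$.

Let $T$ be the matrix of Lemma \ref{tri} for $\Gamma^*$. The last diagonal entry of $T-(t-1)I$ is
\[
k^*-b^*_\ell-c-(t-1)=(r-1)(s-p)-2p.
\]
By Proposition \ref{narrow}, it is less than $s/(4t)$ in absolute value. If $r\neq 1$, then $|r-1|\geq 1/t$, and this contradicts (\ref{large}). Hence $r=1$, which means that $c=sp+2p+1$ and $\psi(t+2-\tau)=t+1$. As $2\leq\tau\leq t$, we obtain $2\leq\psi\leq(t+1)/2$. \epf

The non-trivial eigenvalues of a graph with array (\ref{family}) are too small for the preceding arguments to apply, so we turn to their arithmetic.

\begin{prop}\label{arith}
There is an absolute constant $C_0$ such that every distance-regular graph with diameter $d\geq 3$ and intersection array (\ref{family}), where $s,t,p$ are positive integers and $p\leq(t-1)/2$, satisfies $s\leq C_0t^9$.
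\end{prop}
\pf Put $q:=st$ and $c:=sp+2p+1$. The number of vertices at distance $d$ from a given vertex is $(s+1)q^{d-1}(t-p)/c$. Modulo $c$ we have $ps\equiv-(2p+1)$ and $p(s+1)\equiv-(p+1)$. So $c$ divides $(p+1)(2p+1)^{d-1}t^{d-1}(t-p)$, and $s<2t^{2d-1}$. This settles the case $d\leq 5$.

Now let $d\geq 6$. We may assume that $\epsilon:=\sqrt{t/s}$ is smaller than a suitable absolute constant. All constants implied by $O(\cdot)$ below are absolute; in particular they do not depend on $d$. With $T$ as in Lemma \ref{tri},
\begin{equation}\label{U}
U:=T-(t-1)I=\sqrt s\,H-\mathrm{diag}(t,0,\ldots,0,2p),
\end{equation}
where $H$ is symmetric and tridiagonal, with zero diagonal and with $\sqrt t,\ldots,\sqrt t,\sqrt{t-p}$ next to the diagonal. Let $\xi_1>\cdots>\xi_d$ be the eigenvalues of $U$, and let $f_j$ be the multiplicity of $\xi_j+t-1$ in the graph, which has, say, $n$ vertices.

\medskip
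{\em Step 1: The multiplicities.}
Put $\gamma:=p/t<\frac12$ and $\epsilon':=2p/\sqrt q<\epsilon$. For $0\leq\phi\leq\pi$ let
\[
P:=e^{\mathrm i\phi}+\epsilon,\qquad Q:=1+\epsilon'e^{-\mathrm i\phi}+\gamma e^{-2\mathrm i\phi},\qquad \Theta(\phi):=d\phi+\arg P+\arg Q,
\]
where the arguments are continuous and vanish at $\phi=0$. Consider the matrix $N:=2\cos\phi\,I-U/\sqrt q$ for $0<\phi<\pi$. For $j<d$, its leading principal minor of order $j$ is $N_j:=\mathrm{Im}(e^{\mathrm ij\phi}P)/\sin\phi$. Defining $N_d$ by the same formula, we get
\[
\det N=(2\cos\phi+\epsilon')N_{d-1}-(1-\gamma)N_{d-2}=N_d+\epsilon'N_{d-1}+\gamma N_{d-2}
=\frac{\mathrm{Im}(e^{\mathrm id\phi}PQ)}{\sin\phi}.
\]
In the same way, deleting the first row and column of $N$ leaves the determinant $\mathrm{Im}(e^{\mathrm id\phi}Q)/\sin\phi$. So the first diagonal entry of $N^{-1}$ is
\begin{equation}\label{res}
\frac{\sin(\Theta-\arg P)}{|P|\sin\Theta}.
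\end{equation}

Let $\Theta_0$ be obtained from $\Theta$ by replacing $\epsilon$ and $\epsilon'$ by $0$. With $\kappa:=\frac{1-\gamma}{1+\gamma}\in[\frac13,1]$,
\[
\Theta_0(\phi)=d\phi+\arg(\cos\phi+\mathrm i\kappa\sin\phi),\qquad
\Theta_0'(\phi)=d+\frac{\kappa}{1-(1-\kappa^2)\sin^2\phi}.
\]
The difference $\Theta-\Theta_0$ vanishes at $0$ and $\pi$ and has derivative $O(\epsilon)$, so it is $O(\epsilon\sin\phi)$. Both functions increase from $0$ to $(d+1)\pi$. For $1\leq j\leq d$, define $\phi_j$ and $\chi_j$ by $\Theta(\phi_j)=\Theta_0(\chi_j)=j\pi$. Then $\xi_j=2\sqrt q\cos\phi_j$ and $\phi_j-\chi_j=O(\epsilon\sin\phi_j)$.

The number $\omega$ of Lemma \ref{tri} for $\xi_j$ is the residue of (\ref{res}) with respect to the variable $2\cos\phi$. As $\sin(\arg P)=\sin\phi/|P|$, it equals $2\sin^2\phi_j/(|P|^2\Theta'(\phi_j))$. Since $\Theta_0''=O(1)$ and $(\xi_j+t-1)/(q+t)=O(\epsilon)$, Lemma \ref{tri} gives
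\begin{equation}\label{mult}
f_j=\frac{2n}{F_j}(1+O(\epsilon)),\qquad\mbox{where } F_j:=\frac{\Theta_0'(\chi_j)}{\sin^2\chi_j}.
\end{equation}
As $\chi_{d+1-j}=\pi-\chi_j$, we have $F_{d+1-j}=F_j$.

\medskip
{\em Step 2: Each of the sets
\[
S_1:=\{\xi_1,\xi_d\},\qquad S_2:=\{\xi_2,\xi_{d-1}\},\qquad S_3:=\{\xi_3,\ldots,\xi_{d-2}\}
\]
is closed under algebraic conjugation.}
Conjugate eigenvalues of a graph have equal multiplicities. By (\ref{mult}), it is enough to show that for $j\in\{1,2\}$ and $j<i\leq(d+1)/2$, the ratio $F_j/F_i$ is at least an absolute constant greater than $1$. We have
\[
F_i=(d+\kappa)\csc^2\chi_i+\frac{\kappa(1-\kappa^2)}{1-(1-\kappa^2)\sin^2\chi_i},
\]
and the last term exceeds $\kappa(1-\kappa^2)$ by at least $0$ and at most $(1-\kappa^2)^2/\kappa\leq\frac{64}{27}$. On $[0,\frac\pi2]$ we have $(d+\frac13)\phi\leq\Theta_0(\phi)\leq(d+1)\phi$. Hence
\[
\chi_j\leq x:=\frac{j\pi}{d+1/3},\qquad \frac\pi2\geq\chi_i\geq y:=\frac{(j+1)\pi}{d+1}.
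\]
With $G:=\kappa(1-\kappa^2)/(d+\kappa)\in[0,1]$ and $\eta:=64/(9(3d+1))$, it follows that
\[
\frac{F_j}{F_i}\geq\frac{\csc^2x+G}{\csc^2y+\eta+G}.
\]
So it suffices to bound $\csc^2x/(\csc^2y+\eta)$ below by an absolute constant greater than $1$.

We have $x/y\leq\frac{14}{19}$, and $\phi\cot\phi$ decreases on $(0,\frac\pi2]$, so $\cot^2y\leq 0.543\cot^2x$. Also $\eta<0.375$. If $x\leq\pi/4$, then $\cot x\geq 1$ and
\[
\csc^2y+\eta\leq 1+0.918\cot^2x\leq 0.96\csc^2x.
\]
Only the cases $j=2$, $d\in\{6,7\}$ remain. For $d=6$ we find $\csc^2x>1.4268$ and $\csc^2y+\eta<1.4264$. For $d=7$ we find $\csc^2x>1.75$ and $\csc^2y+\eta<1.5$. This completes Step 2.

\medskip
{\em Step 3: A divisibility condition.}
Let $-E_i$ be the sum of the elements of $S_i$. By Step 2, $E_1,E_2,E_3$ are integers, and by (\ref{U}) their sum is $t+2p<2t$. The spectrum of $\sqrt s\,H$ is symmetric about $0$. The matrices $\sqrt s\,H-r\,\mathrm{diag}(t,0,\ldots,0,2p)$ are irreducible and tridiagonal, so their eigenvalues are simple and their eigenvectors have non-zero first entry. Therefore each eigenvalue is strictly decreasing in $r$, and $\xi_j+\xi_{d+1-j}<0$ for all $j$. It follows that the $E_i$ are positive, and $0<E_1E_2E_3<t^3$.

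By (\ref{U}), the entries of $U$ are algebraic integers, and all but two of them are divisible by $\sqrt s$ in the ring of algebraic integers. So every $3\times 3$ minor of $U$ is divisible by $\sqrt s$. These minors are the entries of the third exterior power of $U$, whose eigenvalues are the products $\xi_i\xi_j\xi_l$ with $i<j<l$. Hence each $\xi_i\xi_j\xi_l/\sqrt s$ is an algebraic integer. As $-E_1E_2E_3$ is a sum of such products, $s$ divides $(E_1E_2E_3)^2$. Thus $s<t^6$. \epf

\noindent{\em Proof of Theorem \ref{higman}:}
Let $C:=\max\{2^{20},C_0\}$, and suppose that $s>Ct^9$. Then (\ref{large}) holds. Propositions \ref{casetwo} and \ref{arith} exclude $D=\ell+2$. So $D=\ell+1$ by Corollary \ref{short}, and Proposition \ref{caseone} applies. \epf

\section{Distance-Regular Graphs with Fixed Smallest Eigenvalue}

In this section we prove the two remaining theorems and discuss what is left open.

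\medskip
\noindent{\em Proof of Theorem \ref{finite}:}
Let $\Gamma$ be such a graph, of order $(s,t)$. It contains an induced star $K_{1,t+1}$, so $t+1\leq m^2$ by interlacing. If $t\geq 2$ and the intersection array is not (\ref{exc}), then Theorem \ref{higman} bounds the valency $s(t+1)$ in terms of $m$, and Theorem \ref{bdkm} leaves finitely many graphs.

If $t=1$, then $\Gamma$ is a line graph. A distance-regular line graph with $c_2=1$ and valency at least three is the line graph of a Moore graph with valency $3$, $7$ or $57$, or the point graph of a generalized $2D$-gon of order $(s,1)$ with $D\in\{3,4,6\}$ (\cite[Theorems 4.2.16, 6.5.1 and 6.7.1]{bcn}). There are finitely many graphs of the first kind. \epf

\noindent{\em Proof of Theorem \ref{diam}:}
We may assume that $D\geq 2$. For $c_2=1$ the result follows from Theorem \ref{finite}. Let $c_2\geq 2$. If the graph contains an induced quadrangle, then $D<m^2$ by \cite[Proposition 3.6]{kb}. By \cite[Theorem 6.2]{kb}, only finitely many distance-regular graphs with $c_2\geq 2$ and smallest eigenvalue at least $-m$ have no induced quadrangle. \epf

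\begin{remark}
{\em (i) The exceptions in Theorem \ref{finite} have valency at most $Cm^{10}$. Indeed, $s\leq t$ gives $k\leq m^4$, while $s>t$ gives $t+1\leq m$. We do not obtain an explicit value for $D(m)$, because we use Theorem \ref{bdkm}.

(ii) In Proposition \ref{caseone}, the dual graph is strongly regular with valency $4(s+1)$, $\lambda=3$ and $\mu=1$. Its multiplicities are integral whenever $s+1$ is a square, and we have not been able to exclude these parameters. No strongly regular graph with $\mu=1$ and $\lambda>0$ is known. The family (\ref{exc}) has smallest eigenvalue $-5$, so it does not occur in Theorem \ref{finite} if $m\leq 4$ or $D\geq 4$.}
\end{remark}

The generalized hexagons of order $(t^3,t)$ show that the exponent in Theorem \ref{higman} cannot be less than $3$. The Odd graphs show that the last statement of Theorem \ref{eigen} fails for girth six. We conjecture that these examples mark the true limits.

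\begin{conj}
Every distance-regular graph with $c_2=1$ and order $(s,t)$, where $t\geq 2$, satisfies $s\leq t^3$.
\end{conj}

\begin{conj}
There is a constant $\epsilon>0$ such that the eigenvalues $\theta\neq k$ of a distance-regular graph with valency $k$ and girth seven satisfy $|\theta|=O(k^{1-\epsilon})$.
\end{conj}

\end{document}
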